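\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,esint,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\bhom}{\overline{\mathbf{b}}}
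\newcommand{\Lbar}{\overline{L}}
\newcommand{\uL}{\underline{L}}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regularization by disorder in nonlinear homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in dimensions $d\geq2$, a random composite can have a $C^\infty$ effective Lagrangian although neither its geometry nor its constituents are smooth. The heterogeneous Lagrangian is uniformly convex and $C^{2,\gamma}$ in the gradient, is merely measurable in space, and depends in each unit cell on an independent, uniformly distributed parameter. We show that the effective Lagrangian, and the expectation of every H\"older continuous local function of the corrector, is infinitely differentiable near each slope at which this parameter affects the effective flux to first order. This covers every slope but one for a checkerboard with continuously distributed moduli, and every slope in the presence of an arbitrarily small random prestress. The conclusion can fail without disorder, at the exceptional slope, and in dimension one.
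\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation: how regular is the effective law of a composite?}

We consider the equation
\begin{equation}\label{e.pde}
-\nabla\cdot D_pL(\nabla u,x)=0\quad\text{in }U\subseteq\Rd,\qquad d\geq2,
\end{equation}
where $L$ is uniformly convex in $p$ and random in $x$. By the theorem of Dal Maso and Modica~\cite{DM}, its solutions are described on large scales by those of
\begin{equation}\label{e.hom}
-\nabla\cdot D\Lbar(\nabla\overline u)=0
\end{equation}
for a deterministic effective Lagrangian $\Lbar$. The regularity of $\Lbar$ is one of the first things one wants to know about this limit. It determines how well the effective law can be interpolated from computed values. Through the solution of Hilbert's 19th problem, it also determines the smoothness of the macroscopic solutions.

Armstrong, Ferguson and Kuusi~\cite{AFK2} proved that $\Lbar$ inherits the smoothness of $L$ in $p$, provided that $L$ is Lipschitz in $x$. However, a composite is usually discontinuous in $x$, with corners and contact points at which gradients blow up, and the laws of its constituents need not be smooth in $p$. In a periodic medium, each of these defects can survive homogenization.

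We show that continuously distributed disorder removes both. For instance, let
\begin{equation*}
L(p,x)=m(x)V(p),
\end{equation*}
where $m$ takes independent values, uniformly distributed in $[1,2]$, on the unit cubes of a lattice, and $V$ is uniformly convex with a minimum at the origin and a bounded, H\"older continuous Hessian. Then $\Lbar\in C^\infty(\Rd\setminus\{0\})$, even if $V$ is nowhere three times differentiable.

\subsection{Background: regularity inherited from the microscopic law}

Uniform convexity and the $C^{1,1}$ bound pass directly from $L$ to $\Lbar$. If $L$ is $C^{2,\gamma}$ in $p$ and measurable in $x$, then $\Lbar\in C^{2,s}$ for some small $s>0$, and one can take $s=\gamma$ under an additional assumption of spatial regularity~\cite{AFK1}. The result of~\cite{AFK2} extends the latter statement to all orders. Related estimates on derivatives of homogenized operators appear in the work of Fischer and Neukamm~\cite{FN} and Clozeau and Gloria~\cite{CG}.

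These arguments differentiate the corrector $\phi_p$ with respect to $p$ in each realization of the medium. They lead to formulas such as
\begin{equation*}
D^3\Lbar(p)\,q^{\otimes3}=\E\int_{[0,1]^d}D_p^3L(p+\nabla\phi_p,x)\,(q+\nabla\psi_{p,q})^{\otimes3}\,dx,
\end{equation*}
where $\psi_{p,q}$ is the linearized corrector. This needs a third derivative of $L$ and a third moment of $\nabla\psi_{p,q}$. Neither is available under our assumptions, and such formulas do not give $\Lbar$ more derivatives than $L$ has.

Randomness is a known source of regularity in neighboring problems. The field of independent, randomly placed charges has a smooth distribution, as found by Holtsmark (see~\cite{Ch}). Bakhtin and Dow~\cite{BD} used shear invariance of the environment to differentiate the effective Lagrangian of a Hamilton--Jacobi--Bellman equation. Duerinckx and Gloria~\cite{DG} proved that linear homogenized coefficients are analytic in a Bernoulli parameter. We are not aware of an earlier proof that disorder raises the regularity of $\Lbar$ in~\eqref{e.hom} above that of $L$ for $d\geq2$.

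\subsection{Summary of the argument}

A change of slope can be imitated near the origin by changing the random parameters in a surrounding shell. Integrating by parts in these parameters replaces a derivative in $p$ by a weight. The next derivative uses another shell, so that the weights are never differentiated. The obstacle is that an exact imitation depends on the linearized coefficients in the shell, and the integration by parts would differentiate those. We proceed in three steps.

\begin{itemize}
\item We pass to a torus of side $N$ and regularize the problem, at the price of an error $N^{-\alpha}$. The linearized coefficients become Lipschitz functions of the solution, with a constant which is a large power of $N$ (Section~\ref{s.model}).

\item Above a scale $N^\ep$, the linearized equation is close to one with constant coefficients (Section~\ref{s.coarse}).

\item We use a \emph{deterministic} imitation, computed from the constant-coefficient equation and invisible to that equation outside the shell. Each resulting error has the same form as the original expression: the derivative of one local quantity, multiplied by another which lives some distance away. The errors are smaller by a power of $N^\ep$, so finitely many repetitions defeat the large Lipschitz constant (Section~\ref{s.ibp}).
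\end{itemize}
Each derivative in $p$ thus costs only $N^{C\ep}$. Since $\ep$ is arbitrary, smoothness follows (Section~\ref{s.proof}).

Several ingredients are borrowed. Integration by parts in the noise is the basic device of Malliavin calculus, and its combination with an approximation and with finite differences is in the spirit of~\cite{DR}. The comparison of Dirichlet and Neumann energies comes from~\cite{AS,AKM}, and the approximation of linearized coefficients by local ones from~\cite{AFK1}. Lemma~\ref{l.rank} rests on the finite-rank approximation of~\cite{BH}. Lemma~\ref{l.cloak} is a simple instance of active cloaking (cf.~\cite{GMO}), and the regularization resembles a multiscale finite element method~\cite{HW}. The main new ingredient is the recursion of Section~\ref{s.ibp}.

\subsection{Assumptions and notation}

Let $\cu_m:=(-\frac123^m,\frac123^m)^d$ and $\cu:=\cu_0$. The cubes $z+\cu$ with $z\in\Zd$ are called \emph{cells}, and the cubes $z+\cu_m$ with $z\in3^m\Zd$ are called \emph{triadic}. We write $\|f\|_{\uL^t(Q)}:=(\fint_Q|f|^t)^{1/t}$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product.

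Let $(\theta_z,\omega_z)_{z\in\Zd}$ be i.i.d. We assume that $\theta_z$ is uniformly distributed in $(0,1)$ and independent of $\omega_z$, which takes values in an arbitrary measurable space. The Lagrangian is
\begin{equation}\label{e.L}
L(p,x):=\mathsf L(p,x-z,\theta_z,\omega_z),\qquad x\in z+\cu,
\end{equation}
where $\mathsf L$ is measurable. We fix $\Lambda,\mathsf M\in[1,\infty)$ and $\gamma\in(0,1]$ and assume the following, for all values of the suppressed variables.
\begin{enumerate}
\item[(L1)] $\mathsf L$ is $C^2$ in $p$, with $\mathsf L(0)=0$, $|D_p\mathsf L(0)|\leq\mathsf M$ and
\begin{equation*}
I_d\leq D_p^2\mathsf L\leq\Lambda I_d,\qquad|D_p^2\mathsf L(p)-D_p^2\mathsf L(p')|\leq\mathsf M|p-p'|^\gamma.
\end{equation*}
\item[(L2)] $\partial_\theta D_p\mathsf L$ exists and is continuous in $(p,\theta)$, with $|\partial_\theta D_p\mathsf L(0)|\leq\mathsf M$ and
\begin{equation*}
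|\partial_\theta D_p\mathsf L(p)-\partial_\theta D_p\mathsf L(p')|\leq\mathsf M(1+|p|+|p'|)^{1-\gamma}|p-p'|^\gamma.
\end{equation*}
\end{enumerate}
No regularity in $x$ is assumed. The normalization $\mathsf L(0)=0$ changes $\Lbar$ only by a constant.

Let $\phi_p$ be the corrector with slope $p$ and put $\xi_p:=p+\nabla\phi_p$. Let $\psi_{p,q}$ be the linearized corrector. Their gradients are $\Zd$-stationary with mean zero, and
\begin{equation*}
\nabla\cdot D_pL(\xi_p,x)=0,\qquad\nabla\cdot\big(D_p^2L(\xi_p,x)(q+\nabla\psi_{p,q})\big)=0\qquad\text{in }\Rd.
\end{equation*}
We recall that $\Lbar(p)=\E\int_\cu L(\xi_p,x)$ and $D\Lbar(p)=\E\int_\cu D_pL(\xi_p,x)$. For a bounded measurable function $\beta$ on $(0,1)$, define $\b_\beta(p)\in\Rd$ by
\begin{equation}\label{e.active}
\b_\beta(p)\cdot q:=\E\left[\beta(\theta_0)\int_\cu\partial_\theta D_p\mathsf L(\xi_p(x),x,\theta_0,\omega_0)\cdot(q+\nabla\psi_{p,q}(x))\,dx\right].
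\end{equation}
Formally, this is the first variation of the effective flux $D\Lbar(p)$ when every $\theta_z$ moves with velocity $\beta(\theta_z)$. We call a slope $p$ \emph{active} if $\b_\beta(p)\neq0$ for some $\beta$.

\subsection{Statement of the main results}

\begin{theorem}[Regularity of $\Lbar$]\label{t.Lbar}
Let $d\geq2$ and assume \emph{(L1)} and \emph{(L2)}. Then $\Lbar$ is $C^\infty$ in a neighborhood of every active slope.
\end{theorem}

This is the case $\mathsf F(\zeta,\theta,\omega)=\int_\cu\mathsf L(\zeta(x),x,\theta,\omega)\,dx$ of a statement about the whole local law of the corrector.

\begin{theorem}[Regularity of the local statistics]\label{t.stat}
Let $d\geq2$ and assume \emph{(L1)} and \emph{(L2)}. Let $\mathsf F(\zeta,\theta,\omega)$ be a measurable real function, with $\zeta\in L^2(\cu;\Rd)$, satisfying
\begin{equation}\label{e.F}
|\mathsf F(0)|\leq\mathsf M,\qquad|\mathsf F(\zeta)-\mathsf F(\zeta')|\leq\mathsf M(1+\|\zeta\|+\|\zeta'\|)^{2-\gamma}\|\zeta-\zeta'\|^\gamma.
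\end{equation}
Then $\Phi(p):=\E[\mathsf F(\xi_p|_\cu,\theta_0,\omega_0)]$ is $C^\infty$ in a neighborhood of every active slope.
\end{theorem}

Functions of $\xi_p|_{\cu_m}$ are covered by regarding $\cu_m$ as a single cell. In the standard models, the active slopes are easily identified.

\begin{corollary}[Hilbert's 19th problem for rough random media]\label{c.models}
Let $d\geq2$. Let $L_0$ have the form~\eqref{e.L}, satisfy \emph{(L1)} and not depend on $\theta$. Below, $z$ is the center of the cell containing $x$.
\begin{enumerate}
\item[(a)] If $L=m(\theta_z)L_0$, with $m\in C^1([0,1])$, $m\geq1$ and $m'>0$, then $\Lbar$ is $C^\infty$ away from its unique minimum point.
\item[(b)] If $L=L_0(p,x)+\theta_zv\cdot p$ or $L=L_0(p+\theta_zv,x)$, with $v\in\Rd\setminus\{0\}$, then $\Lbar\in C^\infty(\Rd)$.
\end{enumerate}
Every weak solution of~\eqref{e.hom} is $C^\infty$, everywhere in case \emph{(b)} and on the open set $\{D\Lbar(\nabla\overline u)\neq0\}$ in case \emph{(a)}.
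\end{corollary}

The disorder, the restriction to active slopes and the assumption $d\geq2$ are all needed.

\begin{proposition}\label{p.sharp}
\emph{(i)} For every $d\geq2$ and $s\in(0,1)$ there is a deterministic periodic $L_0$ satisfying \emph{(L1)}, with all $p$-derivatives of order at least two bounded, whose effective Lagrangian is not $C^{2,s}$.

\emph{(ii)} For every $\gamma\in(0,1)$ there is an example in Corollary~\ref{c.models}\emph{(a)} for which $\Lbar$ is not $C^{2,s}$ near its minimum point for any $s>\gamma$.

\emph{(iii)} For $d=1$ there is an example of the form in Corollary~\ref{c.models}\emph{(b)} for which $\Lbar\notin C^4$.
\end{proposition}

Thus the Lipschitz assumption of~\cite{AFK2} cannot simply be dropped, but adding an arbitrarily small random prestress to the medium in~(i) makes $\Lbar$ smooth. Our theorems do not contain those of~\cite{AFK2}, which allow any law with a finite range of dependence and give expansions of individual solutions. We leave open the cases of purely discrete disorder and of Lagrangians which are only $C^{1,1}$ in $p$.

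\section{A regularized model in finite volume}\label{s.model}

\subsection{Conventions and known estimates}

Fix $\mathsf F$ and an active slope $p_*$. By approximation there is $\beta\in C_c^\infty((0,1))$ such that $\b_*:=\b_\beta(p_*)\neq0$. We put
\begin{equation*}
b(p,x):=\beta(\theta_z)\,\partial_\theta D_p\mathsf L(p,x-z,\theta_z,\omega_z),\qquad x\in z+\cu.
\end{equation*}
All slopes of the nonlinear problem will lie in $B_1(p_*)$. The constants $C<\infty$, $c>0$ and $\alpha\in(0,1]$ may change from line to line and, unless otherwise stated, depend only on the data fixed so far.

For a cube $Q$, define
\begin{equation*}
\nu(Q,p):=\min_{v\in p\cdot x+H_0^1(Q)}\fint_QL(\nabla v,x),\qquad
\nu^*(Q,q):=\max_{v\in H^1(Q)}\fint_Q\big(q\cdot\nabla v-L(\nabla v,x)\big),
\end{equation*}
and let $v(\cdot,Q,p)$ be the minimizer in the first problem. We use two known theorems, which hold for every Lagrangian with i.i.d.\ cells satisfying (L1). A fixed dilation reduces them to the unit range of dependence assumed in the references.

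\begin{theorem}[{\cite[Theorem 3.1]{AS}; see also \cite[Chapter 11]{AKM}}]\label{t.AS}
Let $p$ lie in a fixed bounded set and $q=D\Lbar(p)$. With probability at least $1-C\exp(-c3^m)$,
\begin{equation*}
|\nu(\cu_m,p)-\Lbar(p)|+|\nu^*(\cu_m,q)-\Lbar^*(q)|\leq C3^{-\alpha m},
\end{equation*}
where $\Lbar^*$ is the Legendre transform of $\Lbar$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{AFK1}}]\label{t.diff}
Fix $\mathsf M'<\infty$. With probability at least $1-C\exp(-c3^m)$, the following holds for every $j\geq m$. If $u,v$ solve~\eqref{e.pde} in $\cu_j$ and their gradients are bounded by $\mathsf M'$ in $\uL^2(\cu_j)$, then
\begin{equation*}
\|\nabla u-\nabla v\|_{\uL^2(\cu_m)}\leq C\|\nabla u-\nabla v\|_{\uL^2(\cu_j)}.
\end{equation*}
Here $C$ and $c$ also depend on $\mathsf M'$.
\end{theorem}

We also use the Meyers estimate~\cite{Me}. For some $\sigma>0$, the solution of $\nabla\cdot(a\nabla v+F)=0$ in a cube, with $I_d\leq a\leq\Lambda I_d$ and homogeneous Dirichlet, Neumann or periodic conditions, satisfies $\|\nabla v\|_{\uL^{2+\sigma}}\leq C\|F\|_{\uL^{2+\sigma}}$. In particular, the nonlinear minimizers with affine or periodic conditions have gradients bounded by $C$ in $\uL^{2+\sigma}$. Finally, H\"older's inequality gives, for bounded matrix fields $a,a'$ and fields $\zeta,\zeta'$ bounded in $\uL^2$,
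\begin{equation}\label{e.holder}
\begin{gathered}
\|(a-a')F\|_{\uL^2}\leq C\|a-a'\|_{\uL^2}^\alpha\|F\|_{\uL^{2+\sigma}},\\
\|D_p^2L(\zeta,\cdot)-D_p^2L(\zeta',\cdot)\|_{\uL^2}+\|b(\zeta,\cdot)-b(\zeta',\cdot)\|_{\uL^2}\leq C\|\zeta-\zeta'\|_{\uL^2}^\gamma.
\end{gathered}
\end{equation}

\subsection{Periodization}

Let $N=3^n$ be large and $\T:=\Rd/N\Zd$. We obtain a medium on $\T$ by keeping the cells of $\cu_n$. Let $\xi_p^N$ minimize $\int_\T L(\cdot,x)$ over $p+\nabla H^1(\T)$. If $Q$ is an integer translate of $\cu_n$, then $\nabla v(\cdot,Q,p)$ is a competitor in this problem, and the minimal energy per unit volume is at least $p\cdot q-\nu^*(Q,q)$. By uniform convexity,
\begin{equation}\label{e.per}
\tfrac12\|\xi_p^N-\nabla v(\cdot,Q,p)\|_{\uL^2(Q)}^2\leq\nu(Q,p)+\nu^*(Q,q)-p\cdot q.
\end{equation}
Next, expand $L(\nabla v(\cdot,\cu_m,p),x)$ around $\xi_p$. The linear term has zero expectation, by the corrector equation and because $\E\int_\cu D_pL(\xi_p,x)\cdot\nabla\phi_p=0$. Hence
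\begin{equation}\label{e.corr}
\tfrac12\E\|\xi_p-\nabla v(\cdot,\cu_m,p)\|_{\uL^2(\cu_m)}^2\leq\E[\nu(\cu_m,p)]-\Lbar(p)\leq C3^{-\alpha m}.
\end{equation}
Therefore $\E\|\xi_p^N-\xi_p\|_{\uL^2(\cu_n)}^2\leq CN^{-\alpha}$. Both fields are stationary, jointly with their media. Averaging over the cells of $\cu_n$ and using~\eqref{e.F} and H\"older's inequality, we get
\begin{equation}\label{e.finite}
\big|\E[\mathsf F(\xi_p^N|_\cu,\theta_0,\omega_0)]-\Phi(p)\big|\leq CN^{-\alpha}.
\end{equation}

\subsection{Regularization}

Let $Q$ be a cube which is a union of cells, let $\a$ be a symmetric operator on $L^2(Q;\Rd)$ with $I\leq\a\leq\Lambda I$, and let $F\in L^2(Q;\Rd)$. Denote by $v^{\mathrm D}$ and $v^{\mathrm N}$ the minimizers of $\frac12\langle\nabla v,\a\nabla v\rangle+\langle F,\nabla v\rangle$ over $H_0^1(Q)$ and over $H^1(Q)$. The difference of the two minima is the \emph{duality gap}
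\begin{equation}\label{e.J}
\J_Q(\a,F)=\tfrac12\big\langle\nabla(v^{\mathrm D}-v^{\mathrm N}),\a\nabla(v^{\mathrm D}-v^{\mathrm N})\big\rangle.
\end{equation}

The following deterministic proposition is proved in Appendix~\ref{a.reg}.

\begin{proposition}\label{p.reg}
For all large $N$ there are measurable functions $\mathcal E(\zeta,\theta,\omega)$ and $\mathsf F_N(\zeta,\theta,\omega)$, smooth in $\zeta\in L^2(\cu;\Rd)$, with the following properties.

\emph{(i)} The $\zeta$-derivatives of $\mathcal E$ are $C^1$ in $\theta$. Moreover $I\leq D^2\mathcal E\leq\Lambda I$ and
\begin{gather*}
\|D\mathcal E\|+\|\partial_\theta D\mathcal E\|\leq C(1+\|\zeta\|),\\
|\mathsf F_N|+N^{-C}\big(\|D\mathsf F_N\|+\|D^3\mathcal E\|+\|\partial_\theta D^2\mathcal E\|\big)\leq C(1+\|\zeta\|^2).
\end{gather*}

Let $\mathcal E_z$ be the translate of $\mathcal E(\cdot,\theta_z,\omega_z)$ to the cell $z+\cu$, and let $\Xi=\Xi_p$ minimize $\sum_z\mathcal E_z$ over $p+\nabla H^1(\T)$. Let $\a$ be the operator on $L^2(\T;\Rd)$ which acts on each cell by $D^2\mathcal E_z(\Xi)$, and put
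\begin{equation*}
\b_z:=\beta(\theta_z)\partial_\theta D\mathcal E_z(\Xi)\in L^2(z+\cu;\Rd),\qquad\b:=\sum_z\b_z.
\end{equation*}

\emph{(ii)} We have $\|\Xi_p\|_{L^2(z+\cu)}\leq\|\xi_p^N\|_{L^2(z+\cu)}+1$ for every $z$, and
\begin{equation*}
|\mathsf F_N(\Xi_p|_\cu,\theta_0,\omega_0)-\mathsf F(\xi_p^N|_\cu,\theta_0,\omega_0)|\leq N^{-1}.
\end{equation*}

\emph{(iii)} There are a symmetric matrix field $I_d\leq\tilde a\leq\Lambda I_d$ and a vector field $\tilde b$ with
\begin{equation*}
\|\tilde a-D_p^2L(\xi_p^N,\cdot)\|_{L^2(\T)}+\|\tilde b-b(\xi_p^N,\cdot)\|_{L^2(\T)}\leq N^{-1}
\end{equation*}
such that, for every triadic cube $Q$ and all $P,q\in\Rd$ and $t\in\R$ of norm at most $N$,
\begin{equation*}
\big|\J_Q(\a,\a P+t\b-q)-\J_Q(\tilde a,\tilde aP+t\tilde b-q)\big|\leq N^{-1}.
\end{equation*}
\end{proposition}

We work with this model from now on. For $F\in L^2(\T;\Rd)$, let $\G F:=\nabla w$, where $w\in H^1(\T)$ solves $\nabla\cdot(\a\nabla w+F)=0$. For a deterministic function $h$ on $\T$, define the vector field
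\begin{equation*}
X_h:=\sum_zh(z)\beta(\theta_z)\partial_{\theta_z}
\end{equation*}
on the space of parameters. By the implicit function theorem, $\Xi$ is $C^1$ in $p$ and in the $\theta_z$. Writing $\partial_q$ for the derivative in $p$ in the direction $q$, we have
\begin{equation}\label{e.response}
\partial_q\Xi=q+\G(\a q),\qquad X_h\Xi=\G\Big(\sum_zh(z)\b_z\Big).
\end{equation}

\section{Coarse-graining of the linearized equation}\label{s.coarse}

With the notation of~\eqref{e.J}, define $\RR_QF:=\a\nabla(v^{\mathrm D}-v^{\mathrm N})$, extended by zero outside $Q$. This is linear in $F$, depends on $\a$ only through its restriction to $Q$, and satisfies
\begin{equation}\label{e.Rbound}
\|\RR_QF\|^2\leq2\Lambda\J_Q(\a,F)\leq C\|F\|_{L^2(Q)}^2.
\end{equation}
The field $F-\RR_QF+\a\nabla v^{\mathrm D}=F+\a\nabla v^{\mathrm N}$ is orthogonal to all gradients in $Q$. Thus, if $F$ is supported in $Q$, then $\G(F-\RR_QF)=\indc_Q\nabla v^{\mathrm D}$. In particular,
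\begin{equation}\label{e.outside}
\G F=\G\RR_QF\quad\text{outside }Q.
\end{equation}
Let $\mathcal H(Q)$ be the space of $w\in H^1(Q)$ with $\nabla\cdot\a\nabla w=0$ in $Q$. Then $v^{\mathrm D}-v^{\mathrm N}\in\mathcal H(Q)$, and $\langle\RR_QF,\nabla w\rangle=\langle F,\nabla w\rangle$ for all $w\in\mathcal H(Q)$. Hence $\RR_QF$ is determined by the functional $w\mapsto\langle F,\nabla w\rangle$ on $\mathcal H(Q)$.

Fix $\ep\in(0,\frac1{10})$ and let $r=3^m$ be the largest power of three below $N^\ep$. We call an event \emph{overwhelming} if its complement has probability $O(N^{-j})$ for every $j$. The threshold for ``$N$ large'' and the constants in this probability may depend on $\ep$, but not on the slope $p_0$ below.

\begin{proposition}\label{p.coarse}
There are $\alpha_0\in(0,1]$ and a ball $U$ centered at $p_*$, both independent of $\ep$, such that the following holds for $p_0\in U$ and large $N$. There are a deterministic symmetric matrix $\ahom$ and vector $\bhom$ with
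\begin{equation*}
I_d\leq\ahom\leq\Lambda I_d,\qquad\tfrac12|\b_*|\leq|\bhom|\leq2|\b_*|,
\end{equation*}
and an overwhelming event $\Omega_N$ on which, for every $p\in B_{1/r}(p_0)$, triadic cube $K$ of side $r$ and $(P,t)\in\Rd\times\R$,
\begin{gather}
\|\Xi\|_{\uL^2(K)}+\|\b\|_{\uL^2(K)}\leq C,\label{e.bounded}\\
\big\|\RR_K\big((\a-\ahom)P+t(\b-\bhom)\big)\big\|_{\uL^2(K)}\leq Cr^{-\alpha_0}(|P|+|t|).\label{e.small}
\end{gather}
\end{proposition}

\begin{proof}
Let $\ell$ be the largest power of three below $r^\eta$, where $\eta\in(0,\frac12)$ is chosen in Step~2. On each triadic cube $K'$ of side $\ell$, in $\T$ or in $\Rd$, define
\begin{equation*}
\xi':=\nabla v(\cdot,K',p_0),\qquad a':=D_p^2L(\xi',\cdot),\qquad b':=b(\xi',\cdot)\indc_{\{|b(\xi',\cdot)|\leq\ell\}}.
\end{equation*}
These fields are i.i.d.\ from cube to cube. By the Meyers estimate, $\|b'\|_{\uL^{2+\sigma}(K')}\leq C$ and $\|b'-b(\xi',\cdot)\|_{\uL^2(K')}\leq C\ell^{-\alpha}$.

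\smallskip
\emph{Step 1.} We compare the true coefficients with $(a',b')$. Consider the event on which, for every integer point $z\in\T$, the conclusion of Theorem~\ref{t.AS} at the slope $p_0$ holds in $z+\cu_j$ for $\ell\leq3^j\leq N$, and the conclusion of Theorem~\ref{t.diff} holds around $z$ for $m\leq j\leq n$. Each of these cubes consists of independent cells. By a union bound, the event is overwhelming.

Write $K=z+\cu_m$ and $v_j:=v(\cdot,z+\cu_j,p_0)$. Gluing the minimizers of subcubes produces a competitor in the larger cube. On our event, uniform convexity therefore gives, for $m\leq j<n$,
\begin{equation*}
\|\nabla v_m-\xi'\|_{\uL^2(K)}\leq C\ell^{-\alpha},\qquad\|\nabla v_{j+1}-\nabla v_j\|_{\uL^2(z+\cu_j)}\leq C3^{-\alpha j}.
\end{equation*}
By~\eqref{e.per} and the energy estimate, we also have
\begin{equation*}
\|\xi_{p_0}^N-\nabla v_n\|_{\uL^2(z+\cu_n)}\leq CN^{-\alpha},\qquad\|\xi_p^N-\xi_{p_0}^N\|_{\uL^2(z+\cu_n)}\leq Cr^{-1}.
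\end{equation*}
Theorem~\ref{t.diff} transfers the last three bounds to $K$. Summing them, we find $\|\xi_p^N-\xi'\|_{\uL^2(K)}\leq C\ell^{-\alpha}$. Proposition~\ref{p.reg} and~\eqref{e.holder} now yield~\eqref{e.bounded} and
\begin{equation}\label{e.close}
\|\tilde a-a'\|_{\uL^2(K)}+\|\tilde b-b'\|_{\uL^2(K)}\leq C\ell^{-\alpha}.
\end{equation}

\smallskip
\emph{Step 2.} We homogenize $(a',b')$. Let $\ahom$ be the homogenized matrix of $a'$, let $\psi'_q$ be its correctors, and define
\begin{equation*}
\bhom\cdot q:=\E\fint_{K'}b'\cdot(q+\nabla\psi'_q).
\end{equation*}
The Lagrangian $\frac12P\cdot a'P+tb'\cdot P$ has the effective Lagrangian $\frac12P\cdot\ahom P+t\bhom\cdot P$, up to an additive constant. For this Lagrangian,
\begin{equation*}
|K|^{-1}\J_K(a',a'P+tb'-q)=\nu(K,P)+\nu^*(K,q)-P\cdot q.
\end{equation*}
If $|t|\leq\ell^{-1}$, then after a dilation by $\ell$ it satisfies (L1) with constants independent of $\ell$. We apply Theorem~\ref{t.AS} with $(P,t)=(e_i,0)$ and $(P,t)=(0,\ell^{-1})$, and use that $\J_K$ is quadratic in its second argument. On an overwhelming event we obtain, for all $K$ and all $(P,t)\in\{(e_1,0),\ldots,(e_d,0),(0,1)\}$,
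\begin{equation}\label{e.gap}
|K|^{-1}\J_K\big(a',(a'-\ahom)P+t(b'-\bhom)\big)\leq C\ell^2(r/\ell)^{-\alpha}\leq C\ell^{-1},
\end{equation}
provided that $\eta$ is small enough. Let $\Omega_N$ be the intersection of the events of Steps~1 and~2.

\smallskip
\emph{Step 3.} We prove~\eqref{e.small}. The Dirichlet and Neumann minimizers associated with~\eqref{e.gap} have gradients bounded in $\uL^{2+\sigma}(K)$. By the energy estimate, \eqref{e.holder} and~\eqref{e.close}, these gradients change by at most $C\ell^{-\alpha}$ in $\uL^2(K)$ when $(a',b')$ is replaced by $(\tilde a,\tilde b)$. By~\eqref{e.J}, the normalized gap for $(\tilde a,\tilde b)$ is at most $C\ell^{-\alpha}$. The same holds for $(\a,\b)$ by Proposition~\ref{p.reg}(iii). Now~\eqref{e.small} follows from~\eqref{e.Rbound} and linearity.

\smallskip
\emph{Step 4.} We show that $\bhom\to\b_*$ as $p_0\to p_*$ and $\ell\to\infty$, which determines $U$. Put $a_*:=D_p^2L(\xi_{p_*},\cdot)$ and $b_*:=b(\xi_{p_*},\cdot)$. By~\eqref{e.corr}, we have $\E\fint_{K'}|\xi'-\xi_{p_*}|^2\to0$. Hence $\E\fint_{K'}(|a'-a_*|^2+|b'-b_*|^2)\to0$. All these fields are $\ell\Zd$-stationary, and the energy estimate for stationary correctors gives
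\begin{equation*}
\E\fint_{K'}|\nabla\psi'_q-\nabla\psi_{p_*,q}|^2\leq\E\fint_{K'}|a'-a_*|^2|q+\nabla\psi_{p_*,q}|^2.
\end{equation*}
The right side tends to zero. Indeed, its first factor is bounded and tends to zero in measure, while the second is integrable with a distribution independent of $\ell$. Comparing with~\eqref{e.active} completes the proof.
\end{proof}

\section{Cloaking and integration by parts}\label{s.ibp}

Fix $p_0\in U$. Let $\mu$ be the largest power of three below $r^{\alpha_0/(3d+1)}$, and put
\begin{equation*}
s:=r^2,\qquad R:=\mu s\leq N^{3\ep}.
\end{equation*}
A \emph{block} is a triadic cube of side $R$ in $\T$. In this section, balls and distances in $\T$ refer to the norm $|\ahom^{-1/2}x|$, which is comparable to the Euclidean one.

\subsection{Local observables}

Let $D$ be a union of blocks. An \emph{observable on $D$} is a random variable
\begin{equation*}
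\Psi=\Psi\big(\Xi|_D,(\theta_z,\omega_z)_{z\in D}\big),
\end{equation*}
with values in a normed space, given by a measurable function which is $C^1$ in its first argument. It depends on $p$ only through $\Xi$. We write $\Psi'$ for the derivative with respect to $\Xi|_D\in L^2(D;\Rd)$, and define
\begin{equation*}
\|\Psi\|_*:=\sup_{p\in B_{1/r}(p_0)}\ \sup_{\Omega_N}\big(\|\Psi\|+N^{-A}\|\Psi'\|\big).
\end{equation*}
This norm is submultiplicative. We always have $\|\Xi\|_{L^2(\T)}\leq CN^{d/2}$. By Proposition~\ref{p.reg}(i), the local restrictions of $\a$ and $\b$, and the operators $\RR_Q$, are therefore observables whose derivatives are bounded by $N^C$. We fix the exponent $A$, depending only on the data, so large that the derivatives make no significant contribution to the $\|\cdot\|_*$ bounds in Lemmas~\ref{l.rank} and~\ref{l.ibp} below, and so that
\begin{equation}\label{e.Psi0}
\Psi_0:=\mathsf F_N(\Xi|_\cu,\theta_0,\omega_0)\quad\text{satisfies}\quad\|\Psi_0\|_*\leq CR^d.
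\end{equation}
Here we used~\eqref{e.bounded}.

A family of observables is \emph{tame} if, for some $C'$ independent of $N$ and $p_0$, it has at most $N^{C'}$ members, each lives on at most $C'$ blocks, and $\|\Psi\|+\|\Psi'\|\leq N^{C'}$ in \emph{every} realization. All the families below are obtained from tame ones by a bounded number of products with operators satisfying polynomial bounds, and so are tame. Consequently, the complement of $\Omega_N$ contributes less than any power of $N$ to all the expectations which we consider.

\subsection{Two constructions}

The first lemma replaces an arbitrary source, as seen from a distance, by a combination of smooth deterministic ones. Let $\eta_s$ be a standard even mollifier supported in the Euclidean ball of radius $s$.

\begin{lemma}\label{l.rank}
For each block $Q$ there are at most $C\mu^{2d}$ deterministic fields $F_i$, each of the form $R^{d/2}\eta_s(\cdot-y)e_j$ with $y\in2Q$, and linear operators
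\begin{equation*}
T_i:L^2(Q;\Rd)\to\R,\qquad T:L^2(Q;\Rd)\to L^2(3Q;\Rd),
\end{equation*}
which are observables on $3Q$, such that $\|T_i\|_*\leq C$, $\|T\|_*\leq C\mu^{-1}$ and
\begin{equation*}
\G f=\sum_i(T_if)\,\G F_i+\G Tf\quad\text{outside }3Q,\qquad\text{for all }f\in L^2(Q;\Rd).
\end{equation*}
\end{lemma}

\begin{proof}
Let $y$ range over the centers of a partition of $2Q$ into cubes of side $s/\mu$. Let $w\in\mathcal H(3Q)$. Since $\a$ acts cell by cell, its commutator with a cutoff function at scale $R$ has norm at most $C/R$. The usual proof of the Caccioppoli inequality therefore gives
\begin{equation*}
\|\nabla w\|_{L^2(Q)}\leq CR^{-1}\inf_{t\in\R}\|w-t\|_{L^2(2Q)}+CR^{-1/2}\|\nabla w\|_{L^2(3Q)}.
\end{equation*}
We have $\|w-\eta_s*w\|_{L^2(2Q)}\leq Cs\|\nabla w\|_{L^2(3Q)}$. Moreover, replacing $\eta_s*\nabla w$ on each small cube by its value at the center causes an $L^2(2Q)$ error of at most $C\mu^{-1}\|\nabla w\|_{L^2(3Q)}$. The Poincar\'e inequality for $\eta_s*w$ then yields
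\begin{equation*}
\|\nabla w\|_{L^2(Q)}^2\leq C\mu^{-2}\|\nabla w\|_{L^2(3Q)}^2+C\sum_i\langle F_i,\nabla w\rangle^2.
\end{equation*}
By the Hahn--Banach theorem, there are $k=(k_i)$ and $F\in L^2(3Q;\Rd)$, with $|k|+\|F\|\leq C\|f\|$, such that
\begin{equation*}
\langle f,\nabla w\rangle=\mu^{-1}\langle F,\nabla w\rangle+\sum_ik_i\langle F_i,\nabla w\rangle\qquad\text{for all }w\in\mathcal H(3Q).
\end{equation*}
Thus $\RR_{3Q}(f-\sum_ik_iF_i)=\mu^{-1}\RR_{3Q}F$, and
\begin{equation*}
\min_k\Big(|k|^2+\mu^2\Big\|\RR_{3Q}\Big(f-\sum_ik_iF_i\Big)\Big\|^2\Big)\leq C\|f\|^2.
\end{equation*}
Let $(T_if)_i$ be the minimizer and put $Tf:=\RR_{3Q}(f-\sum_i(T_if)F_i)$. The minimizer solves a linear system whose matrix is at least the identity. Hence these operators are smooth functions of $\a|_{3Q}$, with derivatives bounded by $N^C$. The stated identity follows from~\eqref{e.outside}.
\end{proof}

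The second lemma shows that sources in a shell, all parallel to $\bhom$, can create a given harmonic field inside the shell and no field outside it. It is false when $d=1$.

\begin{lemma}\label{l.cloak}
Suppose that $\nabla\cdot\ahom\nabla V=0$ and $|\nabla V|\leq1$ in $B_{5\rho}$. Then there are $Y,h\in C_c^\infty(B_{2\rho})$ such that
\begin{equation*}
\nabla\cdot(\ahom\nabla Y+\bhom h)=0\ \text{ in }\Rd,\qquad\nabla Y=\nabla V\ \text{ and }\ h=0\ \text{ in }B_\rho,
\end{equation*}
and $|\nabla Y|+|h|+\rho(|\nabla^2Y|+|\nabla h|)\leq C$.
\end{lemma}

\begin{proof}
After a linear change of variables, we may assume that $\ahom=I_d$, $\rho=1$, $V(0)=0$ and $\bhom=\lambda e_1$ with $c\leq\lambda\leq C$. Write $x=(x_1,x')$. Let $W_0$ solve $\Delta'W_0=-\partial_1V(0,x')$ in the $(d-1)$-dimensional ball $\{|x'|<3\}$, with zero boundary values. Then
\begin{equation*}
W(x):=W_0(x')+\int_0^{x_1}V(t,x')\,dt
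\end{equation*}
is harmonic and bounded by $C$ in $B_3$, and $\partial_1W=V$. Choose $\chi\in C_c^\infty(B_2)$ equal to one in $B_1$, and set $Y:=\partial_1(\chi W)$ and $h:=-\lambda^{-1}\Delta(\chi W)$.
\end{proof}

\subsection{The basic identity}

Let $D_1$ be a union of a bounded number of blocks and let $\rho_0\geq R$. There are $\rho\in[\rho_0,C'\rho_0]$, with $C'$ depending on the number of blocks, and points $x_j\in D_1$ such that
\begin{equation}\label{e.cover}
\text{the balls $B_{10\rho}(x_j)$ are disjoint and the balls $B_{\rho/2}(x_j)$ cover $D_1$.}
\end{equation}
To see this, start with $\rho=C\rho_0$ and one point in each block. As long as two of the larger balls meet, discard one of their centers and multiply $\rho$ by $50$.

\begin{lemma}\label{l.ibp}
Let $\Psi$ and $k$ be real observables on $D_1$ and $D_2$, respectively. Assume that~\eqref{e.cover} holds with $R\log N\leq\rho\leq N^{1/2}$, and that $D_2$ does not meet the balls $B_{10\rho}(x_j)$. Let $V$ be a deterministic smooth function with periodic gradient such that $\nabla\cdot\ahom\nabla V=0$ and $|\nabla V|\leq\mathsf v$ in each $B_{5\rho}(x_j)$. Put
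\begin{equation*}
Z:=\nabla V+\G\big((\a-\ahom)\nabla V\big).
\end{equation*}
Then, with $Q$ ranging over all blocks,
\begin{multline}\label{e.ibp}
\E\big[k\,\Psi'[Z]\big]=-\sum_zh(z)\,\E\big[\beta'(\theta_z)k\Psi\big]\\
+\sum_Q\E\big[\Psi'[\G(kf_Q^{\mathrm{out}})]\big]-\sum_Q\E\big[k'[\G(\Psi f_Q^{\mathrm{in}})]\big].
\end{multline}
Here $h$ is deterministic, is supported in the balls $B_{2\rho}(x_j)$ and satisfies $|h|\leq C\mathsf v$. The fields $f_Q^{\mathrm{in}}$ and $f_Q^{\mathrm{out}}$ are $L^2(Q;\Rd)$-valued observables on $Q$. The first vanishes unless $Q$ meets some $B_{2\rho}(x_j)$, the second vanishes if $Q$ lies in some $B_\rho(x_j)$, and
\begin{equation}\label{e.fbounds}
\begin{aligned}
\|f_Q^{\mathrm{in}}\|_*&\leq Cr^{-\alpha_0}R^{d/2}\mathsf v,\\
\|f_Q^{\mathrm{out}}\|_*&\leq Cr^{-\alpha_0}R^{d/2}\Big(\mathsf v+\sup_Q\big(|\nabla V|+s|\nabla^2V|\big)\Big).
\end{aligned}
\end{equation}
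\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.cloak} in each ball, and let $Y$ and $h$ be the sums of the resulting functions. For smooth $W$ and $g$, write
\begin{equation*}
F[W,g]:=(\a-\ahom)\nabla W+\sum_zg(z)\b_z-\bhom g.
\end{equation*}
We have $\G(\a\nabla Y)=-\nabla Y$ and $\G(\ahom\nabla Y+\bhom h)=0$. Hence, by~\eqref{e.response},
\begin{equation}\label{e.twofields}
X_h\Xi=\nabla Y+\G F[Y,h],\qquad Z-X_h\Xi=\nabla(V-Y)+\G F[V-Y,-h].
\end{equation}
With $K$ ranging over the triadic cubes of side $r$, define
\begin{equation*}
f_Q^{\mathrm{in}}:=\sum_{K\subseteq Q}\RR_KF[Y,h],\qquad f_Q^{\mathrm{out}}:=\sum_{K\subseteq Q}\RR_KF[V-Y,-h].
\end{equation*}
They vanish as claimed. To bound them, freeze $\nabla W$ and $g$ at the center of $K$. By~\eqref{e.Rbound}, \eqref{e.bounded} and~\eqref{e.small}, on $\Omega_N$ we have
\begin{equation*}
\|\RR_KF[W,g]\|_{\uL^2(K)}\leq C\sup_K\Big(r^{-\alpha_0}(|\nabla W|+|g|)+r(|\nabla^2W|+|\nabla g|)\Big).
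\end{equation*}
Since $r=r^{-1}s$ and $s\leq\rho$, this gives~\eqref{e.fbounds}. The derivatives in $\Xi$ obey the same bounds with an extra factor $N^C$, which is absorbed by the choice of $A$.

The function $Y$ vanishes on $D_2$, and $\nabla(V-Y)$ vanishes on $D_1$. The blocks on which $F[Y,h]\neq0$ avoid $D_2$, and those on which $F[V-Y,-h]\neq0$ avoid $D_1$. By~\eqref{e.twofields} and~\eqref{e.outside},
\begin{equation}\label{e.two}
X_h\Xi=\sum_Q\G f_Q^{\mathrm{in}}\ \text{ on }D_2,\qquad Z=X_h\Xi+\sum_Q\G f_Q^{\mathrm{out}}\ \text{ on }D_1.
\end{equation}
Since $h$ vanishes on $D_1\cup D_2$, the vector field $X_h$ acts on $k$ and $\Psi$ only through $\Xi$. Integrating by parts in each $\theta_z$, and recalling that $\beta$ has compact support, we get
\begin{equation*}
\E\big[k\,\Psi'[X_h\Xi]\big]+\E\big[\Psi\,k'[X_h\Xi]\big]=\E[X_h(k\Psi)]=-\sum_zh(z)\,\E\big[\beta'(\theta_z)k\Psi\big].
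\end{equation*}
Substituting~\eqref{e.two} yields~\eqref{e.ibp}.
\end{proof}

\subsection{The recursion}

The last two sums in~\eqref{e.ibp} have a common form, to which we give a name. A \emph{term} $\tau$ consists of a real observable $\Psi$ on a set $D_1$, a block $Q$, and an $L^2(Q;\Rd)$-valued observable $f$ on a set $D_2\supseteq Q$. Its \emph{separation} is $\dist(D_1,D_2)$. Its \emph{value} and \emph{weight} are
\begin{equation*}
I(\tau):=\E\big[\Psi'[\G f]\big],\qquad|\tau|:=\|\Psi\|_*\|f\|_*\,\kappa(Q,D_1),
\end{equation*}
where $\kappa(Q,D):=(1+\dist(Q,D)/R)^{-d}$. If $D$ consists of a bounded number of blocks, then
\begin{equation}\label{e.kappa}
\sum_{Q'}\kappa(Q',D)\leq C'\log N,\qquad\sum_{Q'}\kappa(Q',Q)\kappa(Q',D)\leq C'\kappa(Q,D)\log N.
\end{equation}
The second bound follows from the first because, for every $Q'$, one of the two factors is at most $C\kappa(Q,D)$.

\begin{proposition}\label{p.step}
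Fix an integer $j\geq2$ and let $N$ be large, depending on $j$ and $\ep$. Let $\tau$ be a term involving at most $j$ blocks, with separation at least $\Gamma\in[R\log^2N,R\log^jN]$. Then, for all $p\in B_{1/r}(p_0)$,
\begin{equation*}
I(\tau)=\sum_i\E[\Psi_i]+\sum_iI(\tau_i).
\end{equation*}
The real observables $\Psi_i$ and the terms $\tau_i$ each involve at most $j+3^d+1$ blocks. The $\tau_i$ have separation at least $\Gamma/\log^2N$, and
\begin{equation*}
\sum_i\|\Psi_i\|_*\leq R^d|\tau|,\qquad\sum_i|\tau_i|\leq\mu^{-1/2}|\tau|.
\end{equation*}
\end{proposition}

\begin{proof}
In this proof, $C$ may depend on $j$. Put $D_2^+:=D_2\cup3Q$.

\smallskip
\emph{Step 1.} We reduce to deterministic sources. By Lemma~\ref{l.rank},
\begin{equation*}
I(\tau)=\sum_i\E\big[k_i\Psi'[\G F_i]\big]+\E\big[\Psi'[\G Tf]\big],
\end{equation*}
where $k_i:=T_if$ is an observable on $D_2^+$ with $\|k_i\|_*\leq C\|f\|_*$. Splitting $Tf$ over the blocks of $3Q$ expresses the last expectation as the sum of the values of $3^d$ terms. Their separation is at least $\Gamma/2$ and their total weight is at most $C\mu^{-1}|\tau|$.

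\smallskip
\emph{Step 2.} We apply Lemma~\ref{l.ibp}. Fix $i$ and let $V\in H^1(\T)$ solve $\nabla\cdot(\ahom\nabla V+F_i)=0$. Then
\begin{equation*}
\G F_i=\nabla V+\G\big((\a-\ahom)\nabla V\big).
\end{equation*}
The standard bounds for the periodic Green function of a constant-coefficient operator give $|\nabla V(x)|+s|\nabla^2V(x)|\leq CR^{d/2}(s+\dist(x,y))^{-d}$, where $y$ is the center of the support of $F_i$. Thus, for every block $Q'$,
\begin{equation*}
\sup_{Q'}\big(|\nabla V|+s|\nabla^2V|\big)\leq C\mu^dR^{-d/2}\kappa(Q',Q).
\end{equation*}
Choose a covering~\eqref{e.cover} with $\rho_0=\Gamma/\log N$. For large $N$, the balls $B_{10\rho}(x_l)$ of this covering lie at distance at least $\Gamma/2$ from $D_2^+$. Hence Lemma~\ref{l.ibp} applies to $\Psi$ and $k_i$, with
\begin{equation*}
\mathsf v=C\mu^dR^{-d/2}\kappa(Q,D_1).
\end{equation*}

\smallskip
\emph{Step 3.} We estimate the three sums in~\eqref{e.ibp}. The first consists of the expectations of at most $C\rho^d$ observables $-h(z)\beta'(\theta_z)k_i\Psi$. Each lives on $D_1\cup D_2^+$ and one further block. The sum of their norms over $z$ and $i$ is at most
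\begin{equation*}
C\mu^{3d}\rho^dR^{-d/2}|\tau|\leq CrR^{d/2}(\log N)^{jd}|\tau|\leq R^d|\tau|.
\end{equation*}

In the second sum, $\Psi$ is differentiated, and the source $k_if_{Q'}^{\mathrm{out}}$ is an observable on $D_2^+\cup Q'$. If the source is nonzero, then $\dist(Q',D_1)\geq\rho/2-CR\geq\Gamma/\log^2N$. By~\eqref{e.fbounds}, the weight of this term is at most
\begin{equation*}
Cr^{-\alpha_0}\mu^d\|\Psi\|_*\|f\|_*\big(\kappa(Q,D_1)+\kappa(Q',Q)\big)\kappa(Q',D_1).
\end{equation*}

In the third sum the roles are exchanged. Now $k_i$ is differentiated, and the source $-\Psi f_{Q'}^{\mathrm{in}}$ is an observable on $D_1\cup Q'$. If the source is nonzero, the separation is at least $\Gamma/2$. The weight is at most
\begin{equation*}
Cr^{-\alpha_0}\mu^d\|\Psi\|_*\|f\|_*\,\kappa(Q,D_1)\,\kappa(Q',D_2^+).
\end{equation*}

We sum over $Q'$ using~\eqref{e.kappa}, and then over the at most $C\mu^{2d}$ values of $i$. Including the terms of Step~1, the total weight is at most
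\begin{equation*}
C\big(\mu^{-1}+r^{-\alpha_0}\mu^{3d}\log N\big)|\tau|\leq C\mu^{-1}(\log N)|\tau|\leq\mu^{-1/2}|\tau|.
\end{equation*}
The last inequality holds because $\mu$ exceeds a positive power of $N$.
\end{proof}

Iterating this proposition shows that a derivative in $p$ costs a fixed power of $R$, however large the Lipschitz constants of the observables.

\begin{proposition}\label{p.derivative}
Let $(\Psi_i)$ be a tame family of real observables and let $q$ be a unit vector. For large $N$, there is a tame family $(\widetilde\Psi_i)$ of real observables such that
\begin{equation*}
\sum_i\|\widetilde\Psi_i\|_*\leq R^{2d}\sum_i\|\Psi_i\|_*,\qquad
\Big|\partial_q\sum_i\E[\Psi_i]-\sum_i\E[\widetilde\Psi_i]\Big|\leq N^{-1}\quad\text{in }B_{1/r}(p_0).
\end{equation*}
\end{proposition}

\begin{proof}
Fix an integer $J$, to be chosen below independently of $N$. Let $\Psi$ be a member of the family, living on $D_1$. Since $\G(\ahom q)=0$, equation~\eqref{e.response} gives $\partial_q\Xi=q+\G((\a-\ahom)q)$. We apply Lemma~\ref{l.ibp} with $V=q\cdot x$, $k=1$, $D_2=\emptyset$ and a covering with $\rho_0=R\log^{2J+1}N$. The last sum in~\eqref{e.ibp} is absent. Thus $\partial_q\E[\Psi]$ is a sum of
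\begin{itemize}
\item expectations of observables of total norm at most $C'\rho^d\|\Psi\|_*$, and
\item values of terms with separation at least $R\log^{2J}N$ and, by~\eqref{e.fbounds} and~\eqref{e.kappa}, total weight at most $R^{d/2}\|\Psi\|_*$.
\end{itemize}
We apply Proposition~\ref{p.step} to these terms, then to the terms which it produces, and so on, $J$ times. The observables collected along the way form the family $(\widetilde\Psi_i)$. Those arising from $\Psi$ have total norm at most
\begin{equation*}
\big(C'\rho^d+2R^{3d/2}\big)\|\Psi\|_*\leq R^{2d}\|\Psi\|_*.
\end{equation*}
The remaining terms have total weight at most $\mu^{-J/2}R^{d/2}\|\Psi\|_*$.

We estimate the remaining terms crudely. The operator $\G$ is bounded on $L^2$ and $\kappa\geq cN^{-d}$, so $\Omega_N$ contributes at most $CN^{A+d}|\tau|$ to $I(\tau)$. The total contribution of $\Omega_N$ is therefore at most
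\begin{equation*}
CN^{A+2d}\mu^{-J/2}\sum_i\|\Psi_i\|_*.
\end{equation*}
The original family is tame and $\mu$ exceeds a positive power of $N$, so we can choose $J$ to make this less than $\frac12N^{-1}$. With $J$ now fixed, all the families are tame, and the complement of $\Omega_N$ contributes less than $\frac12N^{-1}$ for large $N$.
\end{proof}

\section{Smoothness of the effective Lagrangian}\label{s.proof}

\begin{proof}[Proof of Theorems~\ref{t.Lbar} and~\ref{t.stat}]
It suffices to prove Theorem~\ref{t.stat}. Let $U$ be the ball given by Proposition~\ref{p.coarse}. Fix an integer $k\geq1$, a point $p_0\in U$ and a unit vector $q$. Starting from the observable $\Psi_0$ in~\eqref{e.Psi0}, we apply Proposition~\ref{p.derivative} $k$ times. Let $\Phi_j(t)$ be the sum of the expectations of the $j$th family at the slope $p_0+tq$. For $|t|<1/r$ and large $N$,
\begin{equation*}
|\Phi_j'(t)-\Phi_{j+1}(t)|\leq N^{-1}\quad(0\leq j<k),\qquad|\Phi_k(t)|\leq CR^{2dk+d}.
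\end{equation*}
Integrating $k$ times shows that $\Phi_0(t)$ differs from a polynomial of degree $k-1$ by at most $C(R^{2dk+d}|t|^k+N^{-1})$. By~\eqref{e.finite} and Proposition~\ref{p.reg}(ii),
\begin{equation*}
|\Phi_0(t)-\Phi(p_0+tq)|\leq CN^{-\alpha},
\end{equation*}
where $\alpha$ does not depend on $\ep$. Writing $\Delta_y^k$ for the $k$th forward difference with step $y$, we conclude that
\begin{equation}\label{e.diffs}
|\Delta_{tq}^k\Phi(p_0)|\leq C\big(N^{3\ep(2dk+d)}t^k+N^{-\alpha}\big)\qquad\text{for }0<kt<N^{-\ep}.
\end{equation}
The constant and the threshold for $N$ depend on $k$ and $\ep$, but not on $p_0$, $q$ or $t$.

Choose $\ep$ so small that $3\ep(2dk+d)k/\alpha\leq\frac12$. Given a small $t>0$, let $N$ be the smallest power of three exceeding $t^{-k/\alpha}$. Then $N^{3\ep(2dk+d)}\leq Ct^{-1/2}$, and in particular $kt<N^{-\ep}$. Now~\eqref{e.diffs} reads
\begin{equation*}
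|\Delta_y^k\Phi(p_0)|\leq C|y|^{k-1/2}\qquad\text{for all $p_0\in U$ and all small $y$.}
\end{equation*}
The function $\Phi$ is continuous, by~\eqref{e.F} and the bound $\E\|\xi_p-\xi_{p'}\|_{L^2(\cu)}^2\leq C|p-p'|^2$. The characterization of H\"older spaces by finite differences~\cite[Section~2.5.12]{Tr} gives $\Phi\in C_{\mathrm{loc}}^{k-1,1/2}(U)$. Since $k$ is arbitrary, $\Phi\in C^\infty(U)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.models}]
In each case (L1) and (L2) hold, after enlarging the constants and subtracting $L(0,x)$. In case~(a), take $\beta=m/m'$, so that $\beta\,\partial_\theta D_pL=D_pL$. The flux $D_pL(\xi_p,\cdot)$ is stationary and divergence-free, and hence orthogonal in expectation to $\nabla\psi_{p,q}$. Thus $\b_\beta(p)=D\Lbar(p)$, which vanishes only at the minimum point.

In case~(b), take $\beta=1$. For the first model, $\b_\beta(p)=v$. For the second,
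\begin{equation*}
\b_\beta(p)\cdot v=\E\int_\cu(v+\nabla\psi_{p,v})\cdot D_p^2L(\xi_p,x)(v+\nabla\psi_{p,v})\geq|v|^2.
\end{equation*}
Finally, weak solutions of~\eqref{e.hom} have H\"older continuous gradients by the De Giorgi--Nash estimate. The Schauder estimates make them smooth wherever $\nabla\overline u$ lies in the open set on which $\Lbar$ is smooth.
\end{proof}

\appendix

\section{Construction of the regularized energies}\label{a.reg}

We prove Proposition~\ref{p.reg}. The construction involves two lengths $\delta_1\ll\delta$, each a fixed negative power of $N$. We choose first $\delta$ and then $\delta_1$. We describe the construction in $\cu$ and repeat it in every cell. Unlabeled norms are $L^2$ norms.

\smallskip
\emph{Step 1.} We make the equation linear near the boundary of the cell. Let
\begin{equation*}
\cu':=(1-\delta)\cu,\qquad H(p,x):=\indc_{\cu'}(x)\big(L(p,x)-\tfrac12|p|^2\big),\qquad\tilde L:=\tfrac12|p|^2+H.
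\end{equation*}
The function $H$ is convex in $p$. Let $\tilde\xi$ be the periodic minimizer with slope $p$ for $\tilde L$, and put $\tilde a:=D_p^2\tilde L(\tilde\xi,\cdot)$ and $\tilde b:=\indc_{\cu'}b(\tilde\xi,\cdot)$. Let $\Sigma\subseteq\T$ be the union of the translates of $\cu\setminus\cu'$. The energy and Meyers estimates give
\begin{equation}\label{e.layer}
\|\tilde\xi-\xi_p^N\|_{L^2(\T)}\leq C\|1+|\xi_p^N|\|_{L^2(\Sigma)}\leq C\delta^\alpha N^{d/2}.
\end{equation}
With~\eqref{e.holder}, this proves the first estimate of~(iii) when $\delta$ is small enough.

\smallskip
\emph{Step 2.} We define $\mathcal E$ and $\mathsf F_N$. For $\zeta\in L^2(\cu;\Rd)$, let
\begin{equation*}
\F(\zeta):=\min_{v\in H_0^1(\cu)}\int_\cu\big(H(\zeta+\nabla v,x)+\tfrac12|\nabla v|^2\big),\qquad\V(\zeta):=\indc_{\cu'}(\zeta+\nabla v),
\end{equation*}
where in the second formula $v$ is the minimizer. Both depend only on $\zeta|_{\cu'}$. The function $\F$ is convex with Hessian at most $\Lambda-1$, and $\V$ is Lipschitz in $L^2$. Let $\Pi$ be the orthogonal projection onto the complement of $\nabla H_0^1(\cu)$. If $\zeta$ is a gradient, then $\Pi\zeta$ is the gradient of a harmonic function, and
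\begin{equation}\label{e.schur}
\min_{v\in H_0^1(\cu)}\int_\cu\tilde L(\zeta+\nabla v,x)=\tfrac12\|\Pi\zeta\|^2+\F(\Pi\zeta).
\end{equation}
In particular, $\V(\Pi\tilde\xi)=\indc_{\cu'}\tilde\xi$.

Partition $\cu'$ into congruent cubes of side comparable to $\delta_1$. Let $\mathcal X$ be the space of fields which are constant on each of them and vanish outside $\cu'$, and let $S$ be $\Pi$ followed by the orthogonal projection onto $\mathcal X$. Interior estimates for harmonic functions give, for every gradient $\zeta$,
\begin{equation}\label{e.S}
\|\Pi\zeta\|_{L^\infty(\cu')}\leq C\delta^{-d/2}\|\zeta\|,\qquad\|S\zeta-\Pi\zeta\|_{L^2(\cu')}\leq C\delta_1\delta^{-1}\|\zeta\|.
\end{equation}
For a function $\mathcal A$ on $\mathcal X$, let $\mathcal A^\sharp$ be its mollification at scale $\delta_1$ in each coordinate. Thus $\mathcal A^\sharp(\zeta)$ is an average of $\mathcal A(\zeta+\zeta'')$ over fields with $|\zeta''|\leq C\delta_1$. Since $\dim\mathcal X\leq C\delta_1^{-d}$, each derivative of $\mathcal A^\sharp$ costs a power of $N$. We set
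\begin{equation*}
\mathcal E(\zeta):=\tfrac12\|\zeta\|^2+\F^\sharp(S\zeta),\qquad\mathsf F_N(\zeta):=(\mathsf F\circ\V)^\sharp(S\zeta).
\end{equation*}

\smallskip
\emph{Step 3.} We prove~(i) and~(ii). By the envelope theorem, $D\F(\zeta)=D_pH(\V(\zeta),\cdot)$ and $\partial_\theta\F(\zeta)=\int_{\cu'}\partial_\theta\mathsf L(\V(\zeta),\cdot)$. The map $\V$ has the directional derivative $\indc_{\cu'}(\zeta'+\nabla w)$ in the direction $\zeta'$, where $w\in H_0^1(\cu)$ solves
\begin{equation*}
\nabla\cdot\big(D_p^2H(\V(\zeta),\cdot)(\zeta'+\nabla w)+\nabla w\big)=0.
\end{equation*}
Indeed, the difference quotients converge in $L^2$ by the energy estimate and dominated convergence. Hence, for $t\in\R$,
\begin{equation}\label{e.Q}
\begin{aligned}
\mathcal Q_\zeta(\zeta')&:=\tfrac12D^2\F(\zeta)[\zeta',\zeta']+t\beta(\theta)D\partial_\theta\F(\zeta)[\zeta']\\
&\phantom{:}=\int_{\cu'}\big(\tfrac12D_p^2H(\V(\zeta),\cdot)\zeta'+t\,b(\V(\zeta),\cdot)\big)\cdot(\zeta'+\nabla w).
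\end{aligned}
\end{equation}
These formulas, together with $\|S\|\leq1$ and the properties of the mollification, give~(i).

By~\eqref{e.schur}, the field $\Pi\tilde\xi$ minimizes the sum over the cells of $\frac12\|\zeta\|^2+\F(\Pi\zeta)$ on $p+\nabla H^1(\T)$. By~\eqref{e.S}, this functional differs from $\sum_z\mathcal E_z$ by at most $C\delta_1\delta^{-1}(N^d+\|\zeta\|_{L^2(\T)}^2)$. Uniform convexity yields
\begin{equation}\label{e.Xi}
\|\Xi-\Pi\tilde\xi\|_{L^2(\T)}^2\leq C\delta_1\delta^{-1}N^d.
\end{equation}
The first claim of~(ii) follows from~\eqref{e.Xi} and~\eqref{e.layer}. These bounds and~\eqref{e.S} also show that, for every $\zeta''$ occurring in the mollification,
\begin{equation}\label{e.Sclose}
\|S\Xi+\zeta''-\Pi\tilde\xi\|_{L^2(\cu')}\leq N^C(\delta_1/\delta)^{1/2}.
\end{equation}
Therefore $\|\V(S\Xi+\zeta'')-\xi_p^N\|_{L^2(\cu)}\leq N^C(\delta^\alpha+(\delta_1/\delta)^{1/2})$. In view of~\eqref{e.F}, this proves the second claim. The exponents $C$ in these two estimates do not depend on $\delta$ or $\delta_1$.

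\smallskip
\emph{Step 4.} We compare the duality gaps. The gap $\J_Q(\a,\a P+t\b-q)$ is the difference between the minima of
\begin{equation*}
\tfrac12\langle\nabla u,\a\nabla u\rangle+\langle t\b-q,\nabla u\rangle
\end{equation*}
over $P\cdot x+H_0^1(Q)$ and over $H^1(Q)$, and likewise for $(\tilde a,\tilde b)$. In both problems, we first minimize in each cell with the boundary values fixed. This leaves a functional of those $u$ which are harmonic in each cell. Up to additive constants, which do not affect the gaps, the contribution of the cell $\cu$ is $\frac12\|\nabla u\|^2-\langle q,\nabla u\rangle$ plus
\begin{equation*}
\text{the average of }\mathcal Q_{S\Xi+\zeta''}(S\nabla u)\ \text{ for }(\a,\b),\qquad\mathcal Q_{\Pi\tilde\xi}(\nabla u)\ \text{ for }(\tilde a,\tilde b).
\end{equation*}
The first formula follows from the definition of $\mathcal E$, and the second from completing the square.

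In~\eqref{e.Q}, the Meyers estimate gives $\|\nabla w\|_{L^{2+\sigma}(\cu)}\leq C\|\zeta'\|_{L^\infty(\cu')}$. By~\eqref{e.holder} and the energy estimate, it follows that
\begin{equation*}
|\mathcal Q_{\zeta_1}(\zeta')-\mathcal Q_{\zeta_2}(\zeta')|\leq N^C\|\zeta_1-\zeta_2\|_{L^2(\cu')}^\alpha\big(1+\|\zeta'\|_{L^\infty(\cu')}^2\big)
\end{equation*}
whenever $|t|\leq N$ and the norms of $\zeta_1,\zeta_2$ in $L^2(\cu')$ are at most $CN^{d/2}$. Combining this with~\eqref{e.S} and~\eqref{e.Sclose}, we see that the two reduced functionals differ by at most $N^C\delta^{-C}\delta_1^\alpha(1+\|\nabla u\|_{L^2(Q)}^2)$. All four minimizers satisfy $\|\nabla u\|_{L^2(Q)}\leq N^C$. Taking $\delta_1$ small enough completes the proof of~(iii). \qed

\section{Three counterexamples}

We prove Proposition~\ref{p.sharp}. Suppose that $L=\frac12p\cdot a(x)p+W(p,x)$ with $W\geq0$. Let $\xi=e_1+\nabla\psi$ be the corrected gradient for the linear coefficient $a$, and let $\overline a$ be its homogenized matrix. Put $E(t):=\Lbar(te_1)-\frac12t^2e_1\cdot\overline ae_1$. Expanding the quadratic part of the energy around $t\xi$ gives
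\begin{equation}\label{e.sandwich}
\E\int_\cu\inf_{p\in\Rd}\big(c|p-t\xi|^2+W(p,x)\big)\leq E(t)\leq\E\int_\cu W(t\xi,x).
\end{equation}
If $\Lbar$ is $C^{2,s}$ near the origin and $E(t)=o(t^2)$, then $E(t)=O(|t|^{2+s})$.

\smallskip
(i) We use the example of Meyers~\cite{Me}. Fix $\lambda\in(0,1)$ and let $(\varrho,\varphi)$ be polar coordinates in the $(x_1,x_2)$ plane. In $\cu\cap\{\varrho<\frac14\}$, let $a$ have the eigenvalue $\lambda^2$ in the angular direction and $1$ in the orthogonal directions. Let $a=\lambda I_d$ in the rest of $\cu$, and extend periodically. The function equal to $(4\varrho)^{\lambda-1}x_1$ for $\varrho<\frac14$ and to $x_1$ elsewhere is a solution, since its values and normal fluxes match on $\{\varrho=\frac14\}$. Its gradient is $\xi$, so $|\xi|\asymp\varrho^{\lambda-1}$.

Let $W(p)$ be a small multiple of a smooth nonnegative function which vanishes for $|p|\leq1$ and equals $|p|^2$ for $|p|\geq2$. For small $t$, both sides of~\eqref{e.sandwich} are comparable to
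\begin{equation*}
t^2\int_{\cu\cap\{|t\xi|>1\}}|\xi|^2\asymp|t|^{2/(1-\lambda)}.
\end{equation*}
It remains to choose $\lambda$ so that $2/(1-\lambda)<2+s$, and to multiply $L$ by a constant so that (L1) holds.

\smallskip
(ii) Let $V(p):=|p|^2+W_0(p)$, where $W_0$ is a small multiple of a function which is positive and smooth away from the origin, equals $|p|^{2+\gamma}$ for $|p|\leq1$, and is constant for $|p|\geq2$. Take $L=(1+\theta_z)V(p)$. The upper bound in~\eqref{e.sandwich} is $o(t^2)$ by dominated convergence. The lower bound is at least $c|t|^{2+\gamma}$ for small $t$, because $\xi\neq0$ on a set of positive measure. The minimum point of $\Lbar$ is the origin, and the claim follows.

\smallskip
(iii) Let $d=1$ and $L=V(p)+\theta_zp$, with $V$ as in~(ii). The flux of the corrector is constant, so
\begin{equation*}
\Lbar^*(q)=\int_0^1V^*(q-\theta)\,d\theta,\qquad(\Lbar^*)'(q)=V^*(q)-V^*(q-1).
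\end{equation*}
The function $V^*$ is smooth away from the origin and is not $C^3$ there. Hence $\Lbar^*\notin C^4$ and, by uniform convexity, $\Lbar\notin C^4$. \qed

\begin{thebibliography}{99}
\small

\bibitem{AFK2} S.~Armstrong, S.~J. Ferguson and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. \emph{Arch. Ration. Mech. Anal.} 237 (2020). arXiv:1910.03987.

\bibitem{AFK1} S.~Armstrong, S.~J. Ferguson and T.~Kuusi. Homogenization, linearization and large-scale regularity for nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 74 (2021). arXiv:1805.00467.

\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

\bibitem{AS} S.~N. Armstrong and C.~K. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016). arXiv:1406.0996.

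\bibitem{BD} Y.~Bakhtin and D.~Dow. Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments. arXiv:2305.17276.

\bibitem{BH} M.~Bebendorf and W.~Hackbusch. Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients. \emph{Numer. Math.} 95 (2003).

\bibitem{Ch} S.~Chandrasekhar. Stochastic problems in physics and astronomy. \emph{Rev. Modern Phys.} 15 (1943).

\bibitem{CG} N.~Clozeau and A.~Gloria. Quantitative nonlinear homogenization: control of oscillations. \emph{Arch. Ration. Mech. Anal.} 247 (2023). arXiv:2104.04263.

\bibitem{DM} G.~Dal~Maso and L.~Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368 (1986).

\bibitem{DR} A.~Debussche and M.~Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} 158 (2014).

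\bibitem{DG} M.~Duerinckx and A.~Gloria. Analyticity of homogenized coefficients under Bernoulli perturbations and the Clausius--Mossotti formulas. \emph{Arch. Ration. Mech. Anal.} 220 (2016).

\bibitem{FN} J.~Fischer and S.~Neukamm. Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems. \emph{Arch. Ration. Mech. Anal.} 242 (2021). arXiv:1908.02273.

\bibitem{GMO} F.~Guevara~Vasquez, G.~W. Milton and D.~Onofrei. Active exterior cloaking for the 2D Laplace and Helmholtz equations. \emph{Phys. Rev. Lett.} 103 (2009).

\bibitem{HW} T.~Y. Hou and X.-H. Wu. A multiscale finite element method for elliptic problems in composite materials and porous media. \emph{J. Comput. Phys.} 134 (1997).

\bibitem{Me} N.~G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).

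\bibitem{Tr} H.~Triebel. \emph{Theory of function spaces}. Birkh\"auser, 1983.

\end{thebibliography}

\end{document}
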